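\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\artanh}{\operatorname{artanh}}
\numberwithin{equation}{section}

\begin{document}

\title[Baxter's three-colour model]{The correlation length and the scaling function of Baxter's three-colour model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-colour model, introduced by Baxter in 1970, counts proper three-colourings of the square lattice with a fugacity for each colour. We determine its correlation length and its interfacial tension rigorously for all unequal fugacities, and so confirm the predicted critical exponent $3/4$ for both. The proof is based on an exact description of the two leading eigenvalues of the transfer matrix in finite width, which also yields Baxter's algebraic formula for the free energy. We further prove that, near equal fugacities, the finite-size correction to the free energy converges to the function given by the thermodynamic Bethe ansatz for a sine-Gordon model. The main tools are a cubic functional relation and the maximum principle. In contrast to the earlier derivations, nothing is assumed about the location of Bethe roots or about analyticity.
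\end{abstract}

\maketitle

\section{Introduction}

A \emph{row} of width $N$ is a cyclic sequence $a=(a_j)_{j\in\Z/N\Z}$ of colours $a_j\in\{0,1,2\}$ with $a_j\ne a_{j+1}$. Throughout, $N\ge4$ is even. Two rows $a,b$ are \emph{compatible} if $a_j\ne b_j$ for all $j$. Stacking compatible rows gives the proper three-colourings of a cylinder, such as
$$
\begin{array}{cccccc}
0&1&2&1&0&1\\
1&2&0&2&1&2\\
0&1&2&0&2&1
\end{array}.
$$
In the \emph{three-colour model}, each site of colour $c$ has weight $z_c>0$. By homogeneity we may assume $z_0z_1z_2=1$. We set
$$
B=\tfrac13(z_0z_1+z_1z_2+z_2z_0),
$$
so that $B\ge1$, with equality only if the three fugacities are equal. The \emph{transfer matrix} $V=V_N$ has the entry $V_{b,a}=\prod_j\sqrt{z_{a_j}z_{b_j}}$ if $a,b$ are compatible, and $0$ otherwise. It is symmetric, and we order its eigenvalues so that $\Lambda_1\ge|\Lambda_2|\ge|\Lambda_3|\ge\cdots$.

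For $B=1$ the model is square ice, whose entropy was found by Lieb \cite{Lieb}. Baxter \cite{Bax70} treated arbitrary fugacities by the Bethe ansatz. He obtained for the partition function per site the number $W>0$ given by
\begin{equation}\label{W}
W^2=\frac{64\,(1-9t^2)^{2/3}}{27\,(1+t)^3(1-3t)},\qquad\text{where}\quad \frac{(1-3t^2)^3}{1-9t^2}=B^3,\quad 0\le t<\tfrac13,
\end{equation}
and deduced a phase transition at $B=1$. Stroganov recovered \eqref{W} with his inversion trick \cite{Str79}; see the account in \cite{RS}. Pearce and Seaton \cite{PS} embedded the model in the family of cyclic solid-on-solid models, and Pearce and Batchelor \cite{PB} calculated correlation lengths and interfacial tensions for this family. All these calculations rest on unproved assumptions about Bethe roots or about the zeros of eigenvalues.

Rigorous work has concentrated on the six-vertex model, which contains the case $B=1$. Its free energy is established in \cite{DKKMT}, a correlation length in its ordered regime is computed in \cite{DGHMT}, and scaling limits of its height function are the subject of \cite{DKLM,ADHLM}. Uniform three-colourings are known to be delocalised \cite{CPST}. These results concern weights that do not depend on the height, and so they do not apply when $B>1$. To the best of our knowledge, even the existence of a spectral gap for all $B>1$ has not been proved in the literature.

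For $B>1$, let $p\in(0,1)$ be the unique solution of
\begin{equation}\label{p}
B^3=1+27p^2\prod_{k\ge1}\left(\frac{1-p^{6k}}{1-p^{2k}}\right)^{12}.
\end{equation}
With $q_k=p^{3(2k-1)/4}$, define two numbers in $(0,1)$ by
\begin{equation}\label{etagamma}
\eta=\prod_{k\ge1}\left(\frac{1-q_k}{1+q_k}\right)^2,\qquad
\gamma=\prod_{k\ge1}\left(\frac{1-\sqrt2\,q_k+q_k^2}{1+\sqrt2\,q_k+q_k^2}\right)^2 .
\end{equation}
Our first result determines the top of the spectrum.

\begin{theo}\label{gap}
Suppose that the fugacities are not all equal. Then $\Lambda_2<0$ for large $N$, and, as $N\to\infty$,
$$
\log\frac{\Lambda_1}{|\Lambda_2|}=\eta^{N+o(N)},\qquad \frac{|\Lambda_3|}{\Lambda_1}\longrightarrow\gamma .
$$
\end{theo}

In the usual transfer matrix terminology, the \emph{interfacial tension} is $m=\log(1/\eta)$ and the \emph{correlation length} is $\xi=1/\log(1/\gamma)$. Equations \eqref{p} and \eqref{etagamma} give
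$$
m\sim4\left(\frac{B-1}{9}\right)^{3/8},\qquad \xi^{-1}\sim\sqrt2\,m\qquad(B\to1).
$$
If $z_c=e^{\varepsilon h_c}$ with $h_0+h_1+h_2=0$ and $h\neq0$, then $B-1$ is of order $\varepsilon^2$. Thus an arbitrarily weak preference among the colours opens a gap, of order $|\varepsilon|^{3/4}$. The factor $\sqrt2$ reflects that the gap is governed by a bound state of two interfaces; two free interfaces would give the factor $2$.

The proof of Theorem~\ref{gap} relies on precise information about the leading eigenvalues. Part of it holds in every width and establishes Baxter's formula.

\begin{theo}\label{free}
For all fugacities and all even $N\ge4$, we have $W^N\le\Lambda_1\le2W^N$. The weighted number of proper three-colourings of the $n\times n$ grid is $W^{n^2+o(n^2)}$.
\end{theo}

The same information describes the crossover between the critical and the gapped regime, where $N$ is comparable to $\xi$. We write $*$ for convolution on $\R$ and set
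$$
\varphi_1(\beta)=\frac1{\pi\cosh\beta},\qquad \varphi_2(\beta)=\frac{\sqrt2\cosh\beta}{\pi\cosh2\beta}.
$$

\begin{theo}\label{scaling}
For each $r>0$, the system
\begin{equation}\label{TBA}
\begin{aligned}
\epsilon_1&=r\cosh\beta+\varphi_1*L_1+\varphi_2*L_2,\\
\epsilon_2&=\sqrt2\,r\cosh\beta+2\varphi_2*L_1+\varphi_1*L_2,
\end{aligned}
\qquad L_j=\log(1+e^{-\epsilon_j}),
\end{equation}
has exactly one solution in continuous non-negative functions on $\R$. If $N\to\infty$ and the fugacities vary with $N$ in such a way that $Nm\to r$, then
$$
N\log\frac{\Lambda_1}{W^N}\longrightarrow\frac r{2\pi}\int_{\R}\left(2L_1(\beta)+\sqrt2\,L_2(\beta)\right)\cosh\beta\,d\beta .
$$
\end{theo}

The system \eqref{TBA} is the thermodynamic Bethe ansatz of type $A_3=D_3$ \cite{KM,Zam}. In the physics literature it describes the sine-Gordon model with a soliton and an antisoliton of mass $m$ and one bound state of mass $\sqrt2\,m$. What is new in the three theorems is the proof; we claim no priority for the predicted values.

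Several ingredients have a history. The functional relation in Proposition~\ref{cubic} is of the kind known for solvable models at roots of unity \cite{BaxBook}, and it has the same form as Voros's relation for the quartic oscillator \cite{Voros,DT}. The passage from such relations to integral equations goes back to Zamolodchikov \cite{Zam} and to Kl\"umper and Pearce \cite{KP}, who assume that the relevant functions have no zeros in a strip. Continuation from a frozen limit is used for Bethe roots in \cite{DGHMT,DKKMT}.

We prove the absence of zeros as follows. Unitarity bounds all eigenvalues in the strip. The cubic relation then prevents zeros from entering the strip as the fugacities move away from a frozen limit. Sections~\ref{prelim} and~\ref{transfer} provide the algebraic input, and Section~\ref{zerofree} contains this argument. The theorems are deduced in Sections~\ref{proofs23} and~\ref{proof1}.

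\section{Preliminaries: elliptic face weights}\label{prelim}

Let $\lambda=2\pi/3$ and $p=e^{-\ell}$ with $\ell>0$. We use the Jacobi theta functions
\begin{align*}
[u]&=\theta_1(u)=2p^{1/4}\sin u\prod_{k\ge1}(1-p^{2k})(1-2p^{2k}\cos2u+p^{4k}),\\
S(u)&=\theta_4(u)=\prod_{k\ge1}(1-p^{2k})(1-2p^{2k-1}\cos2u+p^{4k-2})=\sum_{n\in\Z}(-1)^np^{n^2}e^{2inu}.
\end{align*}
The following facts are classical \cite[Chapter~21]{WW}. We have $[u+\pi]=-[u]$ and $S(u+\pi)=S(u)$. Both functions are multiplied by $-p^{-1}e^{-2iu}$ under $u\mapsto u+i\ell$. The addition formulas give
\begin{equation}\label{add}
[\lambda]^2S(w+u)S(w-u)-[u]^2S(w+\lambda)S(w-\lambda)=S(w)^2[\lambda+u][\lambda-u].
\end{equation}
By Jacobi's imaginary transformation, both $[u]$ and $S(u)$ are
\begin{equation}\label{gauss}
\sqrt{\pi/\ell}\;e^{-(u-\pi/2)^2/\ell}\,(1+o(1))\qquad(\ell\to0),
\end{equation}
uniformly for $\re u$ in a compact subset of $(0,\pi)$.

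For $w\in\R$ and $a\in\Z$, put $w_a=w+a\lambda$ and $S_a=S(w_a)>0$. Note that $S_{a+3}=S_a$.

\begin{lem}\label{param}
The fugacities $z_a=S_0S_1S_2/S_a^3$ satisfy \eqref{p}. Up to a permutation of the colours, all fugacities with $B>1$ arise in this way.
\end{lem}

\begin{proof}
As a function of $w$, the quotient $3B=(S_0^3+S_1^3+S_2^3)/(S_0S_1S_2)$ has periods $\pi/3$ and $i\ell$. It has at most one simple pole per cell, so it is constant. We compare the means of the numerator and the denominator over $w\in[0,\pi]$, using the series for the former and the product for the latter. This gives $B=\mathsf a(p^2)/\mathsf b(p^2)$, where
$$
\mathsf a(q)=\sum_{j,k\in\Z}q^{j^2+jk+k^2},\qquad \mathsf b(q)=\prod_{k\ge1}\frac{(1-q^k)^3}{1-q^{3k}}.
$$
Now \eqref{p} is the cubic identity $\mathsf a^3=\mathsf b^3+27q\prod_k(1-q^{3k})^9(1-q^k)^{-3}$ of \cite{BBG}.

Fix $B>1$. The number $y=1/z_0$ determines the pair $\{z_1,z_2\}$. It lies in the interval defined by $y+2y^{-1/2}\le3B$, and it is an endpoint exactly when $z_1=z_2$. We have $z_1=z_2$ for $w=0$ and for $w=\pi/2$. Since $S$ increases on $[0,\pi/2]$, we have $y<1$ in the first case and $y>1$ in the second. Hence $y$ takes all values in the interval as $w$ varies.
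\end{proof}

From now on the fugacities are those of Lemma~\ref{param}. For integers $a,b,c,d$ such that each of $b,d$ differs by $1$ from each of $a,c$, define
$$
r^{ac}_{bd}(u)=\frac1{[\lambda+u]}\times
\begin{cases}
[\lambda-u], & a\ne c,\\
[\lambda]\,S(w_a\pm u)/S_a, & a=c,\ b=d=a\pm1,\\
[u]\sqrt{S_bS_d}/S_a, & a=c,\ b\ne d,
\end{cases}
$$
and set $r^{ac}_{bd}=0$ otherwise. The weights are symmetric in $a,c$ and in $b,d$, and they do not change when $3$ is added to all indices. On the span of the integer paths $(h_0,h_1,\ldots)$ with steps $\pm1$, let $r_j(u)$ be the operator that replaces $h_j=d$ by $b$ with weight $r^{h_{j-1}h_{j+1}}_{bd}(u)$.

The next theorem is the Yang--Baxter equation for Baxter's solid-on-solid model \cite{Bax73}. Up to a common factor, our weights are those of \cite{PS} and the gauge transformed weights of \cite[Section~3]{RS}, where $\varphi=u-\pi/3$.

\begin{theo}\label{YBE}
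We have $r_j(u)\,r_{j+1}(u+v)\,r_j(v)=r_{j+1}(v)\,r_j(u+v)\,r_{j+1}(u)$.
\end{theo}

\begin{lem}\label{weights}
The weights have the following properties.
\begin{enumerate}
\item $r_j(0)=I$ and $r_j(u)r_j(-u)=I$. For real $y$, the operator $r_j(iy)$ is unitary.
\item $r^{ac}_{bd}(\lambda-u)=-\sqrt{S_bS_d/(S_aS_c)}\;r^{bd}_{ac}(u)$.
\item Let $\psi_\pi(h)=\pi h/2$ and $\psi_{i\ell}(h)=\lambda h^2/2+wh$. For $\omega\in\{\pi,i\ell\}$,
$$r^{ac}_{bd}(u+\omega)=e^{i(\psi_\omega(a)+\psi_\omega(c)-\psi_\omega(b)-\psi_\omega(d))}\,r^{ac}_{bd}(u).$$
\item As $u\to\pi/3$, a non-zero weight satisfies
$$[\lambda+u]\,r^{ac}_{bd}(u)\to[\lambda]\,\frac{S_0S_1S_2}{S_aS_c\sqrt{S_bS_d}}.$$
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the only non-trivial entries of $r_j(u)r_j(-u)$ are the diagonal ones with $a=c$, and these are given by \eqref{add}. Unitarity follows since $r_j(u)$ is symmetric and real for real $u$. The other parts are checked on the three types of weights. For (2), use $[2\lambda-u]=-[\lambda+u]$. For (3) with $\omega=i\ell$, the three multipliers are $e^{i\lambda}$, $e^{-i\lambda\mp2iw_a}$ and $e^{-i\lambda}$, because $e^{3i\lambda}=1$. For (4), use $[\pi/3]=[\lambda]$ and $S(w_a\pm\pi/3)=S_{a\mp1}$.
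\end{proof}

We work in the strips
$$
\Sigma=\{0\le\re u\le\lambda\}\quad\text{and}\quad\Sigma'=\{\pi/6\le\re u\le\pi/2\},
$$
whose common \emph{centre line} is $\re u=\pi/3$. Define
$$
\Phi(u)=\prod_{k\in\Z}\left(-\tan^2\tfrac34(u-\tfrac\pi3-ik\ell)\right).
$$
This function is holomorphic on $\Sigma$, has period $i\ell$, and satisfies $\Phi(\lambda-\bar u)=\overline{\Phi(u)}$. It has modulus $1$ on $\partial\Sigma$ and is non-negative on the centre line. Its only zeros in $\Sigma$ are double zeros at $\pi/3+i\ell\Z$. For $|s|\le\pi/3$ we have
\begin{equation}\label{green}
-\log|\Phi(\tfrac\pi3+s+iy)|=2\sum_{k\in\Z}\artanh\frac{\cos(3s/2)}{\cosh(3(y-k\ell)/2)}.
\end{equation}

\begin{lem}\label{Phi}
The maximum of $\Phi$ on the centre line is $\eta^2$. The maximum of $|\Phi|$ on $\Sigma'$ is $\gamma$, and it is attained on $\re u=\pi/6$. Moreover, $\eta^2<\gamma<1$ and
\begin{equation}\label{kappa}
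\lim_{u\to\pi/3}\frac{|[\lambda+u]|}{[\lambda]\,|\Phi(u)|^{1/2}}=W.
\end{equation}
\end{lem}

\begin{proof}
Consider the $y$-derivative of \eqref{green} in the rectangle $|s|<\pi/3$, $0<y<\ell/2$. It is harmonic and vanishes on the boundary, except at $s=y=0$, where it is $-2y/(s^2+y^2)+o(1)$. It is therefore non-positive, and so $|\Phi|$ is maximal at $y=\ell/2$ for each $s$. By \eqref{green}, $|\Phi|$ increases strictly with $|s|$. Finally, $\Phi(\pi/3+i\ell/2)=\eta^2$ and $|\Phi(\pi/6+i\ell/2)|=\gamma$ by \eqref{etagamma}.

Let $Q=p^{1/2}$ and $E_j=\prod_{k\ge1}(1-Q^{jk})$. The limit in \eqref{kappa} is
$$
\kappa=\frac{4\,\theta_1'(0)}{3\,[\lambda]}\prod_{k\ge1}\coth^2\frac{3k\ell}4=\frac8{3\sqrt3}\,\frac{E_4^3E_6^2}{E_{12}E_3^4}.
$$
Put $t=QE_2^2E_{12}^4/(E_4^4E_6^2)$. The $2$-dissections of $E_3^3/E_1$ and $E_1^3/E_3$ in \cite{HGB} state that
$$
1+t=\frac{E_2^2E_3^3E_{12}}{E_1E_4^3E_6^2},\qquad 1-3t=\frac{E_1^3E_{12}}{E_3E_4^3}.
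$$
In particular, $0<t<1/3$. The substitution $Q\mapsto-Q$ sends $t$ to $-t$, $E_1$ to $E_2^3/(E_1E_4)$ and $E_3$ to $E_6^3/(E_3E_{12})$. Hence
$$
1-t^2=\frac{E_2E_6^5}{E_4^5E_{12}},\qquad 1-9t^2=\frac{E_2^9E_{12}^3}{E_4^9E_6^3}.
$$
It follows that
$$
\frac{(1-3t^2)^3}{1-9t^2}=1+\frac{27t^4(1-t^2)}{1-9t^2}=1+27Q^4\frac{E_{12}^{12}}{E_4^{12}}=B^3.
$$
The middle expression increases on $[0,1/3)$, so $t$ is the number in \eqref{W}. Substituting the products into \eqref{W} gives $W^2=\kappa^2$.
\end{proof}

\section{Application of Theorem~\ref{YBE} to transfer matrices}\label{transfer}

Each row lifts to a \emph{height row} $(a_j)_{j\in\Z}$ of integers with steps $\pm1$, uniquely up to adding a multiple of $3$. Its \emph{winding} $a_{j+N}-a_j$ does not depend on $j$ and lies in $6\Z$. For height rows $a,b$ with $|a_j-b_j|=1$ for all $j$, and for $v=(v_1,\ldots,v_N)$, set
$$
X(u;v)_{b,a}=(-1)^{N/2}\prod_{j=1}^Nr^{b_j\,a_{j+1}}_{b_{j+1}\,a_j}(u-v_j).
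$$
All other entries are $0$. This operator preserves the winding and commutes with adding $3$, so it also acts on rows of colours. Indeed, if two rows are compatible, then each lift of the first has exactly one such neighbour among the lifts of the second. We write $X(u)$ for the finite matrix obtained in this way for $v=0$.

By the standard argument \cite[Section~9.6]{BaxBook}, Theorem~\ref{YBE} implies that $X(u;v)$ and $X(u';v)$ commute. (Insert $r(u-u')r(u'-u)=I$ between two columns and move one factor around the cylinder.) Parts (2) and (4) of Lemma~\ref{weights} give
\begin{equation}\label{cross}
X(\lambda-u;v)=X(u;-v)^T,\qquad\lim_{u\to\pi/3}[\lambda+u]^NX(u)=(-1)^{N/2}[\lambda]^NV.
\end{equation}
In particular, $X(u)^*=X(\lambda-\bar u)$.

Let $\omega\in\{\pi,i\ell\}$. By part (3) of the lemma, the shift $v_j\mapsto v_j-\omega$ multiplies the entry $(b,a)$ by
\begin{equation}\label{mult}
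e^{i(\Delta_j-\Delta_{j+1})},\qquad \Delta_j=\psi_\omega(b_j)-\psi_\omega(a_j).
\end{equation}
Since the winding is divisible by $6$, we have $\Delta_1-\Delta_{N+1}\in2\pi\Z$. Hence $X(u)$ has the periods $\pi$ and $i\ell$.

\begin{lem}\label{norm}
Let $y\in\R$ and fix $j$. The entries $X(iy)_{b,a}$ with prescribed colours $b_j$ and $a_j$ form a submatrix of a unitary matrix. Consequently, $\|X(u)\|\le2$ on $\partial\Sigma$.
\end{lem}

\begin{proof}
We may take $j=1$. Let $r_N(iy)\cdots r_1(iy)$ act on the properly coloured paths with $N+1$ steps from the colour $b_1$ to the colour $a_1$. This operator is unitary. Its entry from $(b_1,a_1,\ldots,a_N,a_1)$ to $(b_1,\ldots,b_N,b_1,a_1)$ is $(-1)^{N/2}X(iy)_{b,a}$. Thus $X(iy)$ is a $3\times3$ block matrix with zero diagonal blocks, whose other blocks have norm at most $1$. Its norm is therefore at most $2$. For $\re u=\lambda$, take adjoints.
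\end{proof}

\begin{prop}\label{cubic}
On the rows of winding $s$, we have
$$
X(u)X(u+\lambda)X(u+2\lambda)=X(u)+X(u+\lambda)+X(u+2\lambda)+2(-1)^{s/2}I.
$$
\end{prop}

\begin{proof}
We work with height rows and general $v$. First we show that
\begin{equation}\label{inv}
X(v_j+\lambda;v)\,X(v_j;v)=I.
\end{equation}
By cyclic symmetry, we may take $j=N$. By \eqref{cross}, the entry $(a',a)$ of the product is
$$
\sum_b\prod_{k=1}^Nr^{b_k\,a'_{k+1}}_{b_{k+1}\,a'_k}(v_k-v_N)\;r^{b_k\,a_{k+1}}_{b_{k+1}\,a_k}(v_N-v_k).
$$
The factors with $k=N$ force $b_{N+1}=a_N=a'_N$, which also fixes $b_1$. Now sum over $b_N,b_{N-1},\ldots,b_2$ in this order. By Lemma~\ref{weights}(1), the sum over $b_{k+1}$ gives $1$ if $a'_k=a_k$ and $0$ otherwise. This proves \eqref{inv}.

Let $X_k=X(u+k\lambda;v)$ and $D=X_0X_1X_2-X_0-X_1-X_2$. We regard an entry $D_{b,a}$ as a function of $v_j$, with the other variables generic. It has the multipliers \eqref{mult}, because these telescope in a product of transfer matrices. Modulo $\pi\Z+i\ell\Z$, its only possible poles are simple poles at $u$, $u+\lambda$ and $u+2\lambda$.

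At $v_j=u$ only $X_2$ is singular, and $D=(X_0X_1-I)X_2-X_0-X_1$ is regular by \eqref{inv}. The same holds at the other two points, since commutativity makes $D$ invariant under $u\mapsto u+\lambda$. Thus $D_{b,a}$ is entire in $v_j$. Its multipliers have modulus $1$, so it is bounded and hence constant. It vanishes unless the multipliers equal $1$ for every $j$.

By continuity, we may assume that $w/\pi$ is irrational. Put $\delta_j=b_j-a_j\in\{\pm1,\pm3\}$. For $\omega=i\ell$ we have $\Delta_j=\delta_j\,(w+\lambda(a_j+b_j)/2)$. So the multiplier is $1$ only if $\delta_j=\delta_{j+1}$, and it then equals $e^{\pm i\lambda\delta_j}$. Therefore $D_{b,a}=0$ unless $b=a+3$ or $b=a-3$.

For $b=a+3$, the only contribution comes from $X_0X_1X_2$ with the intermediate rows $a+1$ and $a+2$. At an up-step of $a$, the three weights are of the third type and have product $1$. At a down-step, they are of the first type and have product $-1$. There are $(N-s)/2$ down-steps in a period. Including the three prefactors $(-1)^{N/2}$, the entry is $(-1)^{s/2}$. For $b=a-3$ the two kinds of steps are exchanged, and the result is the same. Passing to colours and setting $v=0$ finishes the proof.
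\end{proof}

The matrices $X(u)$ form a commuting family of normal matrices. We choose an orthonormal basis of joint eigenvectors, each with a definite winding. To a basis vector we attach its eigenvalue $x(u)$ and its \emph{normalised eigenvalue}
$$
g(u)=x(u)\,\Phi(u)^{N/2}.
$$
The function $x$ is elliptic, with poles of order at most $N$ at $\pi/3+\pi\Z+i\ell\Z$ and no others. Hence $g$ is holomorphic on $\Sigma$ and has period $i\ell$. It satisfies $g(\lambda-\bar u)=\overline{g(u)}$, so it is real on the centre line. If $\Lambda$ is the eigenvalue of $V$ on the same vector, then \eqref{kappa} and \eqref{cross} give
\begin{equation}\label{centre}
g(\pi/3)=\Lambda/W^N.
\end{equation}
Lemma~\ref{norm} and the maximum principle give
\begin{equation}\label{bounds}
|g|\le2\ \text{ on }\Sigma,\qquad |x|\le2\ \text{ on }\{\lambda\le\re u\le\pi\}.
\end{equation}
By Proposition~\ref{cubic} and the period $\pi$,
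\begin{equation}\label{rel}
x(u)\,x(u+\lambda)\,x(u+\tfrac\pi3)=x(u)+x(u+\lambda)+x(u+\tfrac\pi3)+c,
\end{equation}
where $c=\pm2$, and $c=2$ for winding $0$. For $u=iy$ we have $x(u+\lambda)=\overline{x(u)}$, and \eqref{rel} becomes
\begin{equation}\label{bdry}
\left(|g(iy)|^2-1\right)g(\tfrac\pi3+iy)=\left(2\re x(iy)+c\right)\Phi(\tfrac\pi3+iy)^{N/2}.
\end{equation}
This identity links the boundary of $\Sigma$ to its centre line.

\section{Eigenvalues without zeros}\label{zerofree}

We start in a frozen limit.

\begin{lem}\label{frozen}
Fix $N$ and $w=\pi/6$, and let $\ell\to0$. There are two normalised eigenvalues $g_\pm$ of winding $0$ such that $|g_\pm|\to1$ uniformly on $\Sigma$ and $g_\pm(\pi/3)\to\pm1$. All other normalised eigenvalues satisfy $g(\pi/3)\to0$.
\end{lem}

\begin{proof}
Let $\Omega=(0,1,0,1,\ldots)$, $\Omega'=(1,0,1,0,\ldots)$ and $G(u)=\Phi(u)^{N/2}X(u)$. The entries $G_{\Omega',\Omega}$ and $G_{\Omega,\Omega'}$ are both equal to
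$$
e(u)=(-\Phi(u))^{N/2}\left(\frac{[\lambda]\,S(u+\pi/6)}{[\lambda+u]\,S(\pi/6)}\right)^N.
$$
This function has no zeros in $\Sigma$, and $e(\pi/3)=V_{\Omega',\Omega}/W^N>0$. By \eqref{gauss}, $|e|\to1$ uniformly on $\re u=0$. By symmetry and the maximum and minimum principles, the same holds on $\Sigma$.

A row $b$ that is compatible with $\Omega$ agrees with $\Omega'$ at some position $j$, since otherwise all its colours would be $2$. If $b\ne\Omega'$, then Lemma~\ref{norm} at this position shows that $|G_{b,\Omega}(iy)|^2$ and $|G_{\Omega,b}(iy)|^2$ are at most $1-|e(iy)|^2$. Since $G(\lambda+iy)=G(iy)^*$, the entry $G_{b,\Omega}$ tends to $0$ uniformly on $\partial\Sigma$, and hence on $\Sigma$. The same holds with $\Omega$ and $\Omega'$ exchanged. Therefore
$$
\|(G(u)\mp e(u))(\Omega\pm\Omega')\|\to0\quad\text{uniformly on }\Sigma.
$$
For each sign, take the inner product with a basis vector whose overlap with $\Omega\pm\Omega'$ is maximal. This gives normalised eigenvalues $g_\pm$ of winding $0$ with $g_\pm\mp e\to0$ uniformly.

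Finally, $z_0=z_1$, and $z_2/z_0\to0$ by \eqref{gauss}. So $V/z_0^N$ tends to a matrix of rank $2$, supported on $\Omega$ and $\Omega'$. As $z_0^N/W^N=e(\pi/3)\to1$, all other eigenvalues of $V/W^N$ tend to $0$.
\end{proof}

\begin{prop}\label{PF}
For all $N$, $\ell$ and $w$, the eigenvalue $\Lambda_1$ belongs to a joint eigenvector of winding $0$ whose normalised eigenvalue satisfies $|g|\ge1$ on $\Sigma$.
\end{prop}

\begin{proof}
Let $Z_s$ be the total weight of all stacks of $M$ rows of winding $s$. Let $F(\alpha,\alpha')$ be the total weight of the height functions on $\{0,\ldots,N/2\}\times\{1,\ldots,M\}$ with first column $\alpha$ and last column $\alpha'$, where the sites in these two columns carry the square roots of their fugacities. Cutting the cylinder into two halves gives
$$
Z_s=\sum F(\alpha,\alpha')\,F(\alpha+s,\alpha'),
$$
where the sum is over all pairs of columns modulo adding $3$ to both. By the Cauchy--Schwarz inequality, $Z_s\le Z_0$. Letting $M\to\infty$, we see that $\Lambda_1$ is the spectral radius of the block of $V$ of winding $0$.

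This block is irreducible. Indeed, a height row $a$ of winding $0$ with minimum $\mu$ is compatible with the row $\mu+|a-\mu-1|$. Iterating leads to a row with only two values, and such rows are clearly connected to each other. By the Perron--Frobenius theorem, $\Lambda_1$ is simple in this block. Its eigenvector is thus a joint eigenvector and depends continuously on $(\ell,w)$. The same is then true of $g$.

Suppose that $g$ has no zeros in $\Sigma$. Then $g>0$ on the centre line, by \eqref{centre}. If $|g(iy)|=|x(iy)|<1$ for some $y$, then the left-hand side of \eqref{bdry} is negative. The right-hand side is non-negative because $c=2$, which is a contradiction. So $|g|\ge1$ on $\partial\Sigma$, and hence on $\Sigma$.

The set of parameters $(\ell,w)$ for which $g$ has no zeros in $\Sigma$ is therefore both open and closed. By Lemma~\ref{frozen} it is not empty, so it contains all parameters.
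\end{proof}

We call a normalised eigenvalue \emph{leading} if $|g|\ge1/2$ on $\Sigma$.

\begin{prop}\label{two}
If $\eta^N\le1/24$, then there are exactly two leading normalised eigenvalues $g_+$ and $g_-$, counted with multiplicity. They have winding $0$ and satisfy
$$
\pm g_\pm(\pi/3)>0,\qquad \big||g_\pm|^2-1\big|\le12\,\eta^N\ \text{ on }\Sigma.
$$
\end{prop}

\begin{proof}
Let $g$ be leading. By \eqref{bounds}, \eqref{bdry} and Lemma~\ref{Phi}, we have $\big||g|^2-1\big|\le12\eta^N$ on $\partial\Sigma$. As $g$ has no zeros, this holds on all of $\Sigma$. Hence $\min_\Sigma|g|$ never lies in $[1/2,1/\sqrt2)$, for any normalised eigenvalue.

The multiset of normalised eigenvalues of a given winding depends continuously on $(\ell,w)$. To see this, note that along a convergent sequence of parameters the joint eigenbases have a convergent subsequence, whose limit is again a joint eigenbasis. So the number of leading $g$ with given winding and given sign of $g(\pi/3)$ is locally constant on the set where $\eta^N\le1/24$. Since $\eta$ increases with $\ell$, this set is connected and contains all small $\ell$. Lemma~\ref{frozen} now gives the claim.
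\end{proof}

Next we derive integral equations. Define the kernels
$$
K_0(y)=\frac3{2\pi\cosh3y},\qquad K_1(y)=\frac3{2\pi\cosh(3y/2)},\qquad K_2(y)=\frac{3\sqrt2\cosh(3y/2)}{2\pi\cosh3y}.
$$
Their Fourier transforms at $\nu$ are
$$
\frac1{2\cosh(\pi\nu/6)},\qquad\frac1{\cosh(\pi\nu/3)},\qquad\frac{\cosh(\pi\nu/6)}{\cosh(\pi\nu/3)},
$$
respectively. Hence $\int K_0=1/2$, $K_1=2K_0*K_2$ and $K_2=K_0+K_0*K_1$. It follows that, for bounded functions $L_1,L_2$, the pair
\begin{equation}\label{sol}
f_1=K_1*L_1+K_2*L_2,\qquad f_2=2K_2*L_1+K_1*L_2
\end{equation}
solves the linear system
\begin{equation}\label{lin}
f_1=K_0*(f_2+L_2),\qquad f_2=2K_0*(f_1+L_1).
\end{equation}
It is the only bounded solution, because a difference of two solutions satisfies $\|\delta f_1\|_\infty\le\frac12\|\delta f_2\|_\infty\le\frac12\|\delta f_1\|_\infty$.

\begin{prop}\label{integral}
Let $g$ be the normalised eigenvalue of Proposition~\ref{PF}. Alternatively, let $g=g_-$ and let $N$ be large, with $\ell$ fixed. Then \eqref{sol} holds for the continuous periodic functions
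\begin{align*}
L_1(y)&=\log\left(1+x(\tfrac\pi3+iy)^{-1}\right), & f_1(y)&=\log|g(\tfrac\pi3+iy)|,\\
L_2(y)&=-\log\left(1-|x(\tfrac\pi6+iy)|^{-2}\right), & f_2(y)&=2\log|g(\tfrac\pi6+iy)|-L_2(y).
\end{align*}
\end{prop}

\begin{proof}
In both cases,
\begin{equation}\label{big}
|x|>1\ \text{ on }\Sigma',\qquad |x(u-\tfrac\pi6)\,x(u+\tfrac\pi6)|>1\ \text{ for }u\in\Sigma',
\end{equation}
where the value $\infty$ is allowed. Indeed, both points $u\pm\pi/6$ lie in $\Sigma$, and one of them lies in $\Sigma'$. In the first case, $|x|\ge1$ on $\Sigma$ and $|x|\ge\gamma^{-N/2}$ on $\Sigma'$. In the second case, these bounds hold with an extra factor $1/2$. In particular, $L_1$ and $L_2$ are well defined.

Let $H$ be a periodic function that is continuous on $\Sigma'$, harmonic in its interior, and invariant under $u\mapsto\lambda-\bar u$. Poisson's formula for the strip reads
$$
H(\tfrac\pi3+i\,\cdot)=2K_0*H(\tfrac\pi6+i\,\cdot).
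$$
For $H=\log|g|$, this is the first equation in \eqref{lin}. For the second equation, we take
$$
H(u)=\log\left|\left(x(u-\tfrac\pi6)\,x(u+\tfrac\pi6)-1\right)\Phi(u-\tfrac\pi6)^{N/2}\,\Phi(u+\tfrac\pi6)^{N/2}\right|.
$$
The function inside the modulus is holomorphic on $\Sigma'$, and it has no zeros there by \eqref{big} and since $g$ has none. On the centre line, $H=f_2$.

To find the boundary values, write $x_0=x(iy)$ and $x_2=x(\pi/3+iy)$. With $c=2$, relation \eqref{rel} is equivalent to
$$
(x_0x_2-1)(1+\bar x_0)=(1+x_0)(1+x_2).
$$
As $x$ is not constant, we get $|x_0x_2-1|=|1+x_2|$, first for generic $y$. By continuity, $H(\pi/6+iy)=f_1(y)+L_1(y)$ for all $y$. Thus \eqref{lin} holds, and \eqref{sol} follows.
\end{proof}

\section{Proofs of Theorems~\ref{free} and~\ref{scaling}}\label{proofs23}

\begin{proof}[Proof of Theorem~\ref{free}]
For $B>1$, the inequalities follow from Proposition~\ref{PF}, \eqref{centre} and \eqref{bounds}. They extend to $B=1$ by continuity.

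Let $Z(M,N)$ be the partition function of the $M\times N$ grid, and let $Z^\circ(M,N)$ be that of the cylinder with $M$ rows of width $N$. Let $U_M$ be the symmetric transfer matrix on proper colourings of a path with $M$ sites, and let $\mu_M$ be its largest eigenvalue. Since $Z(M,N)$ is submultiplicative in each argument, $Z(n,n)^{1/n^2}$ and $\mu_M^{1/M}$ converge to the same limit.

From $Z^\circ(M,N)\le Z(M,N)$ we get $\mu_N\ge\Lambda_1\ge W^N$ for even $N$. Conversely, for even $N$,
$$
\mu_M^N\le\tr U_M^N=Z^\circ(M,N)\le(z_0+z_1+z_2)^N(2W^N)^{M-1}.
$$
Letting $N\to\infty$ gives $\mu_M\le(z_0+z_1+z_2)W^{M-1}$. So the common limit is $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{scaling}]
We begin with uniqueness; see \cite{HR} for a general result of this kind. The substitution $\beta=3y/2$ turns convolution with $K_1$ and $K_2$ into convolution with $\varphi_1$ and $\varphi_2$. So if $(\epsilon_1,\epsilon_2)$ solves \eqref{TBA}, then the bounded functions $f_1=\epsilon_1-r\cosh\beta$ and $f_2=\epsilon_2-\sqrt2\,r\cosh\beta$ satisfy \eqref{lin} in the new variable. The map $\epsilon\mapsto\epsilon+\log(1+e^{-\epsilon})$ is $1$-Lipschitz. For two solutions we therefore have $\|\delta\epsilon_1\|_\infty\le\frac12\|\delta\epsilon_2\|_\infty$ and $\|\delta\epsilon_2\|_\infty\le\|\delta\epsilon_1\|_\infty$, and so they coincide.

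Now let $N\to\infty$ and $Nm\to r$. Then $\ell\to\infty$ and $4Np^{3/4}\to r$. We apply Proposition~\ref{integral} to the eigenvalue $\Lambda_1$. With
$$
d_1(y)=-\tfrac N2\log\Phi(\tfrac\pi3+iy),\qquad d_2(y)=-N\log|\Phi(\tfrac\pi6+iy)|,
$$
the definitions give $L_j=\log(1+e^{-d_j-f_j})$. Thus $L_j\ge0$, and then $f_j\ge0$ by \eqref{sol}. Consequently $L_j\le\min(\log2,e^{-d_j})$, and by \eqref{sol} the functions $f_j$ are uniformly bounded and uniformly Lipschitz.

Substitute $y=\ell/2+2\beta/3$. For fixed $\beta$, the terms $k=0,1$ dominate in \eqref{green}, and we find
$$
d_1\to r\cosh\beta,\qquad d_2\to\sqrt2\,r\cosh\beta.
$$
These two terms also show that $d_j\ge2Np^{3/4}\cosh\beta$ for $0\le y\le\ell$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $f_1,f_2$ converge locally uniformly in $\beta$. By bounded convergence in \eqref{sol}, the limits of $d_j+f_j$ solve \eqref{TBA}. This proves existence. By uniqueness, the whole sequence converges.

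Finally, \eqref{centre} and \eqref{sol} give
$$
N\log\frac{\Lambda_1}{W^N}=Nf_1(0)=N\int_0^\ell\left(\widetilde K_1L_1+\widetilde K_2L_2\right)dy,\qquad \widetilde K_j(y)=\sum_{k\in\Z}K_j(y-k\ell).
$$
As $|y|\to\infty$, we have $K_1(y)\sim\frac3\pi e^{-3|y|/2}$ and $K_2(y)\sim K_1(y)/\sqrt2$. Since $dy=\frac23\,d\beta$, we need the limits
$$
\tfrac23N\widetilde K_1\to\frac r\pi\cosh\beta,\qquad\tfrac23N\widetilde K_2\to\frac r{\sqrt2\,\pi}\cosh\beta,
$$
which follow from these asymptotics. On $0\le y\le\ell$, the functions $N\widetilde K_j$ are bounded by a constant times $\cosh\beta$, and $L_j\le e^{-(r/3)\cosh\beta}$ for large $N$. Dominated convergence completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{gap}}\label{proof1}

In this section, $\ell$ and $w$ are fixed. We first bound the eigenvalues that are not leading.

\begin{lem}\label{upper}
If $g_N$ is a normalised eigenvalue in width $N$ that is not leading, then $\limsup_{N\to\infty}|g_N(\pi/3)|\le\gamma$.
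\end{lem}

\begin{proof}
By \eqref{bounds} and Montel's theorem, we may assume that $g_N\to g$ locally uniformly in the interior of $\Sigma$, and that $g(\pi/3)\ne0$. Then $g$ has only finitely many zeros per period on the centre line. By \eqref{bdry}, $|g_N|\to1$ almost everywhere on $\partial\Sigma$. Since $|g_N|$ is subharmonic and bounded by $2$, dominated convergence in the Poisson integral gives $|g|\le1$.

We claim that $g$ has a zero in $\Sigma'$. If not, there is a $\delta>0$ such that $|g_N|\ge\delta$ on $\Sigma'$ for large $N$. By \eqref{bdry}, $|g_N|\to1$ uniformly on $\partial\Sigma$. Suppose that $g_N(u)=0$ for some $u\in\Sigma$. By symmetry, we may assume $0<\re u<\pi/6$. The corresponding eigenvalue $x$ vanishes at $u$, so \eqref{rel} and \eqref{bounds} give
$$
|x(u+\tfrac\pi3)|=|x(u+\lambda)+c|\le4.
$$
But $u+\pi/3$ lies in $\Sigma'$, where $|x|\ge\delta\gamma^{-N/2}$. Hence $g_N$ has no zeros in $\Sigma$ for large $N$. By the minimum principle, it is leading. This contradiction proves the claim.

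In fact, $g$ has two zeros $u_1,u_2\in\Sigma'$ per period, counted with multiplicity. A zero off the centre line has a mirror image under $u\mapsto\lambda-\bar u$. On the centre line, $g$ is real and periodic, so the number of its zeros there is even.

The map $u\mapsto\tan\frac34(u-\pi/3)$ takes the interior of $\Sigma$ conformally onto the unit disc and sends $\pi/3$ to $0$. Jensen's inequality for the zeros $u_j+ik\ell$ gives
$$
|g(\pi/3)|\le|\Phi(u_1)|^{1/2}\,|\Phi(u_2)|^{1/2}\le\gamma.\qedhere
$$
\end{proof}

Write $\rho_k(N)=\Lambda_k/W^N$. By Proposition~\ref{two} and Lemma~\ref{upper}, for large $N$ we have $\rho_1=g_+(\pi/3)$ and $\rho_2=g_-(\pi/3)<0$. Moreover,
\begin{equation}\label{limsup}
|\rho_1|,\ |\rho_2|=1+O(\eta^N),\qquad\limsup_{N\to\infty}|\rho_3|\le\gamma.
\end{equation}

Next we insert $|g_\pm|=1+O(\eta^N)$ into the definitions in Proposition~\ref{integral}. Uniformly in $y$, we obtain
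$$
L_1=\pm\Phi(\tfrac\pi3+iy)^{N/2}+O(\eta^{2N}),\qquad
L_2=-\log\left(1-|\Phi(\tfrac\pi6+iy)|^N\right)+O(\eta^N\gamma^N).
$$
Evaluating the first equation of \eqref{sol} at $y=0$ gives
\begin{equation}\label{expand}
\log|g_\pm(\pi/3)|=\pm I_N+J_N+O(\eta^{2N}+\eta^N\gamma^N),
\end{equation}
where
$$
I_N=\int_\R K_1(y)\,\Phi(\tfrac\pi3+iy)^{N/2}\,dy,\qquad
J_N=-\int_\R K_2(y)\log\left(1-|\Phi(\tfrac\pi6+iy)|^N\right)dy.
$$
The kernels are positive and integrable. So Lemma~\ref{Phi} gives
$$
I_N=\eta^{N+o(N)},\qquad J_N=\gamma^{N+o(N)}.
$$
As $\eta^2<\gamma$, the error term in \eqref{expand} is exponentially smaller than each of $I_N$ and $J_N$. Subtracting the two instances of \eqref{expand}, we get
$$
\log\frac{\Lambda_1}{|\Lambda_2|}=2I_N(1+o(1))=\eta^{N+o(N)}.
$$

It remains to show that $\liminf|\rho_3|\ge\gamma$. For this we use the symmetry of the torus. For even $M,N\ge4$, both $\tr V_N^M$ and $\tr V_M^N$ count the weighted colourings of the $M\times N$ torus. With $R(N,M)=\sum_{k\ge3}\rho_k(N)^M$, this reads
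\begin{equation}\label{torus}
\rho_1(N)^M+\rho_2(N)^M+R(N,M)=\rho_1(M)^N+\rho_2(M)^N+R(M,N).
\end{equation}
Fix $\gamma'\in(\gamma,1)$ and an integer $A$ such that $3\gamma'^A<\gamma^2$ and $\eta^A<\gamma^2$. Let $M,N\to\infty$ with $AM\le N\le5AM$. By \eqref{limsup},
$$
R(M,N)\le3^M\gamma'^N=o(\gamma^{2M}),\qquad \rho_1(N)^M+\rho_2(N)^M=2+o(\gamma^{2M}).
$$
On the other hand, we apply \eqref{expand} in width $M$. The terms linear in $I_M$ cancel, and so
$$
\rho_1(M)^N+\rho_2(M)^N=2+2NJ_M+O\!\left(N^2(I_M+J_M)^2+N\eta^{2M}+N\eta^M\gamma^M\right)=2+\gamma^{M+o(M)},
$$
where we used $\eta^2<\gamma$ once more. Hence \eqref{torus} gives $R(N,M)=\gamma^{M+o(M)}$.

For large $N$, this applies both to $M=2\lfloor N/(4A)\rfloor$ and to $2M$. All terms of $R(N,M)$ are non-negative, so
$$
|\rho_3(N)|^M\ge\frac{R(N,2M)}{R(N,M)}=\gamma^{M+o(M)}.
$$
Together with \eqref{limsup}, this shows that $|\Lambda_3|/\Lambda_1\to\gamma$. Theorem~\ref{gap} is proved.\qed

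\section{Future work}

The proof of Lemma~\ref{upper} suggests that the eigenvalues below the leading pair are classified by the zeros of $g$. A zero on the centre line should correspond to an interface, and a mirror pair on $\partial\Sigma'$ to a bound state. Proving this, with multiplicities, would extend Theorem~\ref{scaling} to excited states. A second problem is to determine the exact decay rates of particular correlation functions. This requires matrix elements between eigenvectors, which we have not studied.

\end{document}
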